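# ON CURVES IN VERY GENERAL REAL HYPERSURFACES

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbf P^4$ be a very general real hypersurface of degree $d\ge6$. We prove that if $X(\mathbf R)=\emptyset$ and $4$ divides $d$, then every geometrically integral curve in $X$ has odd geometric genus. This answers a question of O. Benoist and O. Wittenberg. If $X(\mathbf R)\ne\emptyset$, we prove that the algebraic classes in $H_1(X(\mathbf R);\mathbf Z/2)$ are the multiples of the plane section.

Both statements follow from a Noether–Lefschetz theorem for integral equivariant cohomology. It concerns cycles of codimension $c$ on hypersurfaces of large degree in any smooth projective real variety of dimension $2c\ge4$.

## §0. Statement of the main results

Let $X$ be a smooth projective variety over $\mathbf R$. Put $G=\mathrm{Gal}(\mathbf C/\mathbf R)$, $\mathbf F_2=\mathbf Z/2$ and $\mathbf Z(c)=(\sqrt{-1})^c\,\mathbf Z$. There is an equivariant cycle class map
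$$\mathrm{cl}:CH^c(X)\to H^{2c}_G(X(\mathbf C);\mathbf Z(c)),\tag{0–1}$$
and there is the map of A. Borel and A. Haefliger [BH],
$$\mathrm{cl}_{\mathbf R}:CH^c(X)\to H^c(X(\mathbf R);\mathbf F_2).\tag{0–2}$$
The image of (0–2) is denoted by $H^c_{\rm alg}(X(\mathbf R);\mathbf F_2)$. For curves, the Poincaré dual of this image is denoted by $H_1^{\rm alg}(X(\mathbf R);\mathbf F_2)$.

The first map determines the second, by V. A. Krasnov [Kr]. When $X(\mathbf R)$ is empty, it determines the parity of the genus of a curve, by O. Benoist and O. Wittenberg [BW1].

Suppose that $X$ is a hypersurface in $\mathbf P^4$. Its topology and Hodge theory then give no obstruction to the equality $H_1^{\rm alg}=H_1$, or to the existence of a curve of even genus. Both properties would follow from the real integral Hodge conjecture for $X$ (see [BW1, Theorem A]). That conjecture is proved in [BW2] for cubics and for quartics without real points. For higher degrees, the following question is raised in [BW2, §9], just before Example 9.14.

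> Let $d\ge8$ be divisible by $4$. Is there a smooth hypersurface of degree $d$ in $\mathbf P^4_{\mathbf R}$ which contains no geometrically integral curve of even geometric genus?

Example 9.14 of [BW2] gives such hypersurfaces over the field of real Puiseux series, but this does not produce one over $\mathbf R$. For obstructions of cycle-theoretic nature on other real varieties, see [BW1, §4]. We answer the question by controlling the image of (0–1).

Let $P$ be a smooth projective geometrically connected real variety with a very ample line bundle $\mathcal O(1)$. Fix a countable field $k\subset\mathbf R$ over which both are defined. We call a real hypersurface $X\in|\mathcal O(d)|$ *very general* if it lies on no proper closed $k$-subvariety of $|\mathcal O(d)|$. Such hypersurfaces are smooth, and they are dense in the Euclidean topology. For a projective space one can take $k=\mathbf Q$.

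**Theorem 0.1.** *Let $\dim P=2c$, where $c\ge2$. There is an integer $d_0$ with the following property. If $d\ge d_0$ and $X\in|\mathcal O(d)|$ is a very general real hypersurface, then the image of (0–1) is contained in the image of the restriction map*
$$H^{2c}_G(P(\mathbf C);\mathbf Z(c))\to H^{2c}_G(X(\mathbf C);\mathbf Z(c)).$$
*For $P=\mathbf P^{2c}$ one can take $d_0=2c+2$.*

Let $\omega$ be the generator of $H^1(G;\mathbf Z(1))$. Let $h$ and $\eta$ be the classes of a hyperplane section under (0–1) and (0–2) respectively.

**Theorem 0.2.** *Let $X\subset\mathbf P^4$ be a very general real hypersurface of degree $d\ge6$, and let $Z$ be a $1$-cycle on $X$. Then*
$$\mathrm{cl}(Z)=mh^2+\varepsilon\omega^4,\qquad m=(\deg Z)/d\in\mathbf Z,\quad\varepsilon\in\{0,1\}.\tag{0–3}$$
*If $X(\mathbf R)\ne\emptyset$, then $\varepsilon=0$ and $\mathrm{cl}_{\mathbf R}(Z)=m\eta^2$.*

**Theorem 0.3.** *Let $X\subset\mathbf P^4$ be a very general real hypersurface of even degree $d\ge6$ with $X(\mathbf R)=\emptyset$. Then $X$ contains a geometrically integral curve of even geometric genus if and only if $d\equiv2\pmod4$.*

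Hypersurfaces without real points form a non-empty open set in each even degree. Thus the question above has a positive answer for every $d\ge8$ divisible by $4$.

For hypersurfaces with real points we get the following.

**Corollary 0.4.** *Let $X\subset\mathbf P^4$ be a very general real hypersurface of degree $d\ge6$.*

*(i) The group $H_1^{\rm alg}(X(\mathbf R);\mathbf F_2)$ is generated by the class of a plane section.*

*(ii) A smooth link in $X(\mathbf R)$ can be $C^\infty$-approximated by non-singular real algebraic curves if and only if its class mod $2$ is zero or is the class of a plane section.*

*(iii) For every $d\ge6$ there are such $X$ with $H_1^{\rm alg}(X(\mathbf R);\mathbf F_2)\ne H_1(X(\mathbf R);\mathbf F_2)$.*

*Proof.* Part (i) is contained in Theorem 0.2. A link in the real locus of a smooth projective threefold can be approximated exactly when its class is algebraic ([BK, Theorem 1.1]; see also [BW2, §6.2]). This gives (ii).

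For (iii), consider the affine equation
$$(x_1^2+x_2^2-2)^2+x_3^2+x_4^2=1.$$
It cuts out a copy of $S^1\times S^2$ transversally. A small very general perturbation of degree $d$ therefore has a real component $S^1\times S^2$ lying in $\mathbf R^4$. The class $\eta$ vanishes on this component. By (i), the circle $S^1\times\{\mathrm{pt}\}$ has a non-algebraic class. ∎

In higher dimensions, Theorem 0.1 gives

**Theorem 0.5.** *Under the assumptions of Theorem 0.1, every class in $H^c_{\rm alg}(X(\mathbf R);\mathbf F_2)$ extends to $P(\mathbf R)$. In particular, for a very general real hypersurface of degree $d\ge2c+2$ in $\mathbf P^{2c}$, this group is generated by $\eta^c$.*

We now describe the method. A cycle on a very general hypersurface moves in a family. By theorems of M. Green and C. Voisin [G], [V] and of M. Nori [N], the rational class of this family extends to the ambient space. This alone is not enough, since the real invariants above are $2$-torsion. In §1 we show that the extension is integral, by evaluating it on the small tori which vanish at a normal crossing point. In §2 we pass to equivariant cohomology. Theorems 0.2, 0.3 and 0.5 are proved in §3.

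Several ingredients have earlier relatives. Iterated degeneration was used to detect torsion classes at the generic point by O. Gabber in the appendix to [CT]. Monodromy was applied to coniveau with finite coefficients by S. Bloch and H. Esnault [BE]. Constraints from weights on limits of Abel–Jacobi invariants appear in [GGK]. The torus and the sphere of §1 are the familiar fibre and section of a maximal degeneration.

## §1. Integral classes in families of complex hypersurfaces

In this section all varieties are complex, and we identify them with their spaces of complex points. Put $N=2c=\dim P\ge4$, and assume $d\ge N+1$.

Let $S\subset|\mathcal O(d)|$ be the set of smooth hypersurfaces. For a smooth connected variety $T$ with a morphism $T\to S$, put $P_T=P\times T$, and let $X_T\subset P_T$ be the induced family. The pair $(P_T,X_T)$ is a locally trivial fibration over $T$.

For $X\in S$, the Lefschetz theorem gives $H_q(P,X;\mathbf Z)=0$ for $q<N$. Hence, for any $b\in T$,
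$$H_q(P_T,X_T;\mathbf Z)=0\ \ (q<N),\qquad H_N(P,X_b;\mathbf Z)\twoheadrightarrow H_N(P_T,X_T;\mathbf Z).\tag{1–1}$$

We call a Zariski closed subset $W\subset X_T$ *thin* if it has codimension at least $c$ in every fibre. Put $Y=X_T\setminus W$. Then $H_q(X_T,Y;\mathbf Z)=0$ for $q<N$, and the triple $(P_T,X_T,Y)$ gives an exact sequence
$$H_N(X_T,Y;\mathbf Z)\to H_N(P_T,Y;\mathbf Z)\to H_N(P_T,X_T;\mathbf Z)\to0.\tag{1–2}$$
None of these three pairs has homology below degree $N$. So for each of them $H^N(\,\cdot\,;A)=\mathrm{Hom}(H_N(\,\cdot\,;\mathbf Z),A)$ for every abelian group $A$.

The main step of the paper is

**Proposition 1.1.** *Let $T\to S$ be a smooth morphism, let $W$ be thin, and let $e\in H^N(P_T,Y;\mathbf Q)$. If $e$ takes integer values on $H_N(X_T,Y;\mathbf Z)$, then it takes integer values on $H_N(P_T,Y;\mathbf Z)$.*

The proof needs two lemmas. The first is a relative form of classical Lefschetz theory, for which we refer to [L] and [V, Chapters 2 and 3].

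**Lemma 1.2.** *Let $X\in S$ and $A\in H_N(P,X;\mathbf Z)$. Suppose that $\partial A\cdot\Sigma=\pm1$ for some class $\Sigma\in H_{N-1}(X;\mathbf Z)$ which vanishes in $P$. Then the orbit of $A$ under $\pi_1(S)$ generates $H_N(P,X;\mathbf Z)$.*

*Proof.* Take a Lefschetz pencil through $X$, and another smooth member $X'$ of it. The thimbles $\Delta_j$ of the pencil generate $H_N(P\setminus X',X\setminus X';\mathbf Z)$. By the Thom isomorphism, the cokernel of the map from this group to $H_N(P,X;\mathbf Z)$ embeds in $H_{N-2}(X',X\cap X';\mathbf Z)$. The last group is zero by the Lefschetz theorem. So the $\Delta_j$ generate $H_N(P,X;\mathbf Z)$.

Each thimble is defined by a path from $X$ to a smooth point of the discriminant. The discriminant is irreducible, so the thimbles are conjugate under $\pi_1(S)$ up to sign.

The local monodromy $g_j$ is represented by a diffeomorphism of the pair $(P,X)$ which is the identity outside a ball $B_j$ around the node. Thus $g_jA-A$ comes from
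$$H_N(B_j,B_j\cap X;\mathbf Z)\cong H_{N-1}(B_j\cap X;\mathbf Z)=\mathbf Z\,\partial\Delta_j.$$
Its boundary is the usual variation of $\partial A$. The Picard–Lefschetz formula therefore gives
$$g_jA-A=\pm(\partial A\cdot\partial\Delta_j)\,\Delta_j.$$

By conjugacy, the subgroup generated by the orbit of $A$ contains $(\partial A\cdot\partial\Delta_j)\Delta_l$ for all $j$ and $l$. The class $\Sigma$ is an integral combination of the $\partial\Delta_j$, so the integers $\partial A\cdot\partial\Delta_j$ have no common divisor. Hence the subgroup contains every $\Delta_l$. ∎

Next we construct a class $A$ to which Lemma 1.2 applies. Let a dense Zariski open subset $S^\circ\subset S$ be given.

Choose a point $p\in P$ and sections $x_0,\dots,x_N$ of $\mathcal O(1)$ such that the functions $z_j=x_j/x_0$, $1\le j\le N$, are local coordinates centred at $p$. After rescaling, they identify a neighbourhood $B$ of $p$ with the polydisc $|z_j|\le2$. Put
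$$F_0=x_1\cdots x_N\,(x_0-x_1-\dots-x_N)\,x_0^{d-N-1}.$$
For a section $F_1$ of $\mathcal O(d)$ close to $x_0^d$, consider the pencil $X_t=\{F_0=tF_1\}$ and the function $f=F_0/F_1$.

Near $p$ we have $f=uz_1\cdots z_N$, where $u$ is a unit. Put $y_j=z_j$ for $j<N$, and $y_N=uz_N$. These are coordinates on a small polydisc around $p$, whose size can be taken independent of $F_1$. In them $f=y_1\cdots y_N$.

Fix positive real numbers $w_1,\dots,w_N$ which have sum $1$ and are linearly independent over $\mathbf Q$. Fix a small $t_0>0$. For $0<t\le t_0$ put
$$\tau_t=\{\,|y_j|=t^{w_j}\ \text{for all } j,\quad y_1\cdots y_N=t\,\}\subset X_t.\tag{1–3}$$
This is a torus of dimension $N-1$. Let $A_t$ be the cone over $\tau_t$ with vertex $p$, formed in the coordinates $y$. It is a relative $N$-cycle of $(P,X_t)$.

Suppose first that $F_1=x_0^d$. The function $f=z_1\cdots z_N(1-\sum z_j)$ is strictly log-concave on the open real simplex $z_j>0$, $\sum z_j<1$, and it vanishes on the boundary. Its level set $f=t_0$ in the simplex is therefore a smooth sphere $\Sigma$.

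This sphere meets $\tau_{t_0}$ only at the point $y_j=t_0^{w_j}$. At that point the tangent space of $\Sigma$ is the real tangent space of $X_{t_0}$, and the tangent space of $\tau_{t_0}$ is $\sqrt{-1}$ times it. So the intersection is transversal.

Since $f$ is a submersion along $\Sigma\cup\tau_{t_0}$, this configuration persists for $F_1$ close to $x_0^d$. Thus
$$\tau_{t_0}\cdot\Sigma=\pm1\quad\text{for a sphere }\Sigma\subset X_{t_0}\cap B.\tag{1–4}$$
The class of $\Sigma$ vanishes in $P$, because $B$ is contractible.

We now choose such an $F_1$ defining a member of $S^\circ$. Only finitely many $X_t$ then lie outside $S^\circ$. Multiplying $F_1$ by a suitable complex number close to $1$, we arrange that
$$X_t\in S^\circ\quad\text{for all }0<t\le t_0.\tag{1–5}$$
Let $L$ be the Zariski open subset of the $t$-line on which $X_t\in S^\circ$.

**Lemma 1.3.** *Let $C\to L$ be a connected finite étale covering, and let $\gamma:(0,t_0]\to C$ be a continuous lift of the interval. Let $W\subset X_C$ be thin, and put $Y=X_C\setminus W$. Then for all small $t$ the torus $\tau_t\times\gamma(t)$ lies in $Y$, and every class $e\in H^N(P_C,Y;\mathbf Q)$ vanishes on $A_t\times\gamma(t)$.*

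*Proof.* We omit the factor $\gamma(t)$ from the notation. Let $\bar C$ be the smooth completion of $C$. As $t\to0$, the point $\gamma(t)$ tends to a point of $\bar C$. At that point choose a local parameter $s$ with $s^n=t$ for some $n\ge1$, and with $s>0$ along $\gamma$.

*Step 1. Rational functions on the tori.* The variety $X_C$ is smooth and connected. Its function field is $\mathbf C(P)\otimes_{\mathbf C(t)}\mathbf C(C)$, where $t=f$. This field embeds in the fraction field of the domain
$$R=\mathbf C\{y_1,\dots,y_N\}[s]/(s^n-y_1\cdots y_N).$$

An element of $R$ has the form $\sum_{l=0}^{n-1}g_l(y)s^l$ with convergent power series $g_l$. We regard it as a series in monomials $y^\alpha$, where $s=(y_1\cdots y_N)^{1/n}$. By the choice of the $w_j$, distinct monomials have distinct weights $\sum\alpha_jw_j$. Only finitely many of these weights lie below any given bound.

Parametrize $\tau_t$ by $y_j=t^{w_j}e^{i\theta_j}$ with $\sum\theta_j=0$, and $s=t^{1/n}$. On $\tau_t$, the monomial $y^\alpha$ is $t^{\sum\alpha_jw_j}$ times a character of the torus. So the term of least weight dominates any non-zero series. Taking quotients, we see that every non-zero rational function $v$ on $X_C$ satisfies
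$$v|_{\tau_t}=a\,y^\alpha\,(1+o(1)),\qquad a\ne0,\quad t\to0.\tag{1–6}$$
Here the error term tends to zero uniformly, together with its first derivatives in $\theta$. This has three consequences.

(a) The form $dv/v$ is bounded on $\tau_t$, in the coordinates $\theta$, as $t\to0$.

(b) For small $t$, the torus $\tau_t$ misses any given proper closed subvariety of $X_C$. To see this, take an affine neighbourhood $U$ of $p$. Then apply (1–6) to a non-zero regular function on $X_C\cap(U\times C)$ which vanishes on the subvariety. In particular, $\tau_t\subset Y$.

(c) In any projective compactification $\bar Y$ of $Y$, the tori $\tau_t$ converge uniformly to a single point. Indeed, divide the homogeneous coordinates of $\bar Y$ by one of least weight. A ratio of positive weight tends to $0$. A ratio of weight zero has $\alpha=0$ in (1–6), so it tends to a constant.

*Step 2. Weights in cohomology.* Consider the exact sequence of mixed Hodge structures
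$$H^N(P_C,X_C;\mathbf Q)\to H^N(P_C,Y;\mathbf Q)\to H^N(X_C,Y;\mathbf Q).$$
By (1–1), the first group embeds in $H^N(P,X_b;\mathbf Q)$ for $b\in C$. The latter has weights at most $N$, since $P$ and $X_b$ are projective. The third group is spanned by the classes of the components of $W$ of codimension $c$, so it is pure of weight $N$. Hence the middle group has weights at most $N$.

Choose a smooth projective compactification $\bar Y$ such that $D=\bar Y\setminus Y$ is a simple normal crossing divisor and $Y\to P_C$ extends to $\bar Y\to P\times\bar C$. The cohomology of $(P_C,Y)$ is computed by the cone of the restriction map between the $C^\infty$ logarithmic de Rham complexes. In each of the two complexes, forms of degree $q$ with at most $r$ logarithmic factors contribute weights at most $q+r$ (see [D] and [PS, Chapters 3–5]).

Thus $e$, being of weight at most $N$, is represented by a pair $(\xi,\beta)$ with $d\beta=\xi|_Y$, where:

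- $\xi$ is a closed smooth $N$-form on $P\times\bar C$;
- $\beta$ is an $(N-1)$-form which locally on $\bar Y$ can be written as
$$\beta=\beta_0+\sum_j\frac{dv_j}{v_j}\wedge\beta_j.\tag{1–7}$$

Here the forms $\beta_0,\beta_j$ are smooth, and the $v_j$ are algebraic local coordinates in which $D$ is a union of coordinate hyperplanes.

*Step 3. Passing to the limit.* By (b), for small $t$ the $A_t$ form a continuous family of relative cycles of $(P_C,Y)$. So the number
$$e(A_t)=\int_{A_t}\xi-\int_{\tau_t}\beta$$
does not depend on $t$. The first integral tends to zero, because the volume of $A_t$ does.

For the second integral, use (1–7) with coordinates $v_j$ centred at the limit point given by (c). On $\tau_t$ the functions $v_j$ tend to zero, and the forms $dv_j/v_j$ stay bounded by (a). Hence $dv_j$ and $d\bar v_j$ tend to zero uniformly. Each of the smooth forms $\beta_0,\beta_j$ has degree at least $N-2>0$, so its restriction to $\tau_t$ tends to zero. Therefore $\int_{\tau_t}\beta\to0$, and $e(A_t)=0$. ∎

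*Proof of Proposition 1.1.* By (1–2), the reduction of $e$ modulo $\mathbf Z$ defines a homomorphism
$$\varphi:H_N(P_T,X_T;\mathbf Z)\to\mathbf Q/\mathbf Z.$$
We must show that $\varphi=0$.

Since $T\to S$ is dominant, there are a dense open subset $S^\circ\subset S$, a connected finite étale covering $T'\to S^\circ$, and an $S$-morphism $T'\to T$. Make the construction (1–3)–(1–5) for this $S^\circ$, and put $X=X_{t_0}$. Each point $b\in T'$ over $X$ gives a restriction
$$\varphi_b:H_N(P,X;\mathbf Z)\to\mathbf Q/\mathbf Z$$
of $\varphi$.

Lift $(0,t_0]$ to a path $\gamma$ in $T'$ with $\gamma(t_0)=b$. It lies in a component $C$ of the preimage of $L$. The value of $\varphi$ on $A_t\times\gamma(t)$ does not depend on $t\in(0,t_0]$. For small $t$ it is zero, by Lemma 1.3 applied to the pull-backs of $W$ and $e$. Thus $\varphi_b(A_{t_0})=0$ for every $b$ over $X$.

Now fix $b$, and let $g$ be a loop in $S^\circ$ based at $X$. Its lift to $T'$ which ends at $b$ starts at some point $b'$ over $X$. Hence
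$$\varphi_b(gA_{t_0})=\varphi_{b'}(A_{t_0})=0.$$
The map $\pi_1(S^\circ)\to\pi_1(S)$ is surjective. So $\varphi_b=0$ by (1–4) and Lemma 1.2. By (1–1), $\varphi=0$. ∎

**Corollary 1.4.** *If $T\to S$ is smooth, then $H^q(P_T,X_T;\mathbf Z)=0$ for $q\le N$.*

*Proof.* For $q<N$ this follows from (1–1). For $q=N$, apply Proposition 1.1 with $W=\emptyset$. It shows that every homomorphism $H_N(P_T,X_T;\mathbf Z)\to\mathbf Q$ has integer values. This holds also for all rational multiples of the homomorphism, so it is zero. ∎

We now state the two known results which we need.

**Nori's theorem** ([N, Theorem 4]; see also [V, Chapter 8]). *If $d$ is large enough, then for every smooth morphism $T\to S$ one has $H^q(P_T,X_T;\mathbf Q)=0$ for $q\le2(N-1)$.*

**The Green–Voisin theorem** ([G]; see also [V, Chapter 7]). *Let $X\subset\mathbf P^{2c}$ be a very general complex hypersurface of degree $d\ge2+4/(c-1)$. Then every homologically trivial cycle of codimension $c$ on $X$ has torsion Abel–Jacobi invariant.*

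For $P=\mathbf P^{2c}$ we put $d_0=2c+2$, which is at least $2+4/(c-1)$. In general we take $d_0\ge N+1$ so large that Nori's theorem holds for all $d\ge d_0$.

**Theorem 1.5.** *Let $d\ge d_0$, and let $T\to S$ be smooth. Let $\mathcal Z\subset X_T$ be a closed subscheme of pure codimension $c$ which is flat over $T$. Then its class $[\mathcal Z]\in H^N(X_T;\mathbf Z)$ is the restriction of a class in $H^N(P_T;\mathbf Z)$.*

*Proof.* We first prove the statement with rational coefficients. When Nori's theorem applies, this is immediate, since $N+1\le2(N-1)$.

Let $P=\mathbf P^{2c}$ and $d\ge2c+2$. Write $\pi:X_T\to T$ for the projection, and let $\delta$ be the degree of the fibres of $\mathcal Z$. The cycle class $\mathcal Z'=d\mathcal Z-\delta h^c$ is homologically trivial on the fibres. By the Green–Voisin theorem, its normal function is torsion at very general points of $T$. Being holomorphic, it is killed by a single non-zero integer.

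The cohomology class of this normal function is the component of $[\mathcal Z']$ in $H^1(T;R^{N-1}\pi_*\mathbf Q)$ (see [V, §8.2.2]). This component is therefore zero, and $[\mathcal Z']$ lies in the second step of the Leray filtration. For $q\le N-2$, the sheaf $R^q\pi_*\mathbf Q$ is the constant sheaf $H^q(P;\mathbf Q)$. So the second step of the filtration comes from $P_T$. Hence $[\mathcal Z']$ and $[\mathcal Z]$ extend rationally.

Now let $W$ be the support of $\mathcal Z$, and put $Y=X_T\setminus W$. Let $\zeta\in H^N(X_T,Y;\mathbf Z)$ be the cycle class with supports. Consider the exact sequence
$$H^N(P_T,Y)\to H^N(X_T,Y)\to H^{N+1}(P_T,X_T).$$
The image of $\zeta$ on the right is the coboundary of $[\mathcal Z]$, which we have just shown to vanish rationally. So $\zeta$ lifts to a class $e\in H^N(P_T,Y;\mathbf Q)$.

By Proposition 1.1, $e$ is an integral class. The group $H^N(X_T,Y;\mathbf Z)$ has no torsion, so $e$ is an integral lift of $\zeta$. Its image in $H^N(P_T;\mathbf Z)$ restricts to $[\mathcal Z]$. ∎

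*Remark 1.6.* For $P=\mathbf P^4$, restriction to a fibre in Theorem 1.5 shows that $d$ divides the degree of every curve on a very general complex hypersurface of degree $d\ge6$. This is the weakest of the conjectures of P. Griffiths and J. Harris [GH]. Compare the results of J. Kollár [Ko] and M. Paulsen [P] for special degrees. For the real problems we need the statement on the whole of $X_T$; see Remark 2.1.

## §2. Proof of Theorem 0.1

We return to real varieties. Let $X$ be very general of degree $d\ge d_0$. It is enough to treat an integral subvariety $Z\subset X$ of codimension $c$.

Regard $S$ as a variety over $k$. By assumption, the point of $S(\mathbf R)$ given by $X$ defines an embedding $k(S)\subset\mathbf R$. The subvariety $Z$ is defined over a finitely generated extension $K$ of $k(S)$ inside $\mathbf R$. Write $K=k(T_0)$ for an integral $k$-variety $T_0$ dominating $S$. After shrinking $T_0$, the morphism $T_0\to S$ is smooth, and $Z$ spreads out to a closed subscheme of $X_{T_0}$ which is flat over $T_0$.

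The inclusion $K\subset\mathbf R$ is a real point $b$ of $T_0$. Let $T$ be the component of $T_0\otimes_k\mathbf R$ containing $b$. It is smooth and has a real point, so $T(\mathbf C)$ is connected. We obtain a real flat family $\mathcal Z\subset X_T$ whose fibre at $b$ is $Z\subset X$.

Consider the spectral sequence of equivariant cohomology [Gr, Chapter V] for the pair:
$$H^p\bigl(G;H^q(P_T(\mathbf C),X_T(\mathbf C);\mathbf Z(c))\bigr)\Longrightarrow H^{p+q}_G(P_T(\mathbf C),X_T(\mathbf C);\mathbf Z(c)).$$
By Corollary 1.4, its rows with $q\le2c$ are zero. Hence the forgetful map
$$H^{2c+1}_G(P_T(\mathbf C),X_T(\mathbf C);\mathbf Z(c))\to H^{2c+1}(P_T(\mathbf C),X_T(\mathbf C);\mathbf Z(c))\tag{2–1}$$
is injective.

The obstruction to extending $\mathrm{cl}(\mathcal Z)$ equivariantly to $P_T(\mathbf C)$ is its coboundary, which lies in the source of (2–1). By Theorem 1.5, the image of this obstruction under (2–1) is zero. So $\mathrm{cl}(\mathcal Z)$ is the restriction of a class in $H^{2c}_G(P_T(\mathbf C);\mathbf Z(c))$.

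The point $b$ is fixed by $G$. Restricting to the fibre over $b$, we get a class in $H^{2c}_G(P(\mathbf C);\mathbf Z(c))$ which extends $\mathrm{cl}(Z)$. ∎

*Remark 2.1.* For a single hypersurface $X\subset\mathbf P^4$, the analogue of (2–1) has kernel $H^1(G;H^3(X(\mathbf C);\mathbf Z))$, which is in general non-zero. Knowing the complex cohomology class of a curve therefore does not determine its equivariant class. It is the passage to the family that removes this kernel.

## §3. Applications to real loci and to the genus of curves

We use the same letters $h$ and $\omega$ for the reductions mod $2$. For a real variety $V$, the group $G$ acts trivially on $V(\mathbf R)$. So there is a natural decomposition
$$H^q_G(V(\mathbf R);\mathbf F_2)=\bigoplus_j H^j(V(\mathbf R);\mathbf F_2)\,\omega^{q-j}.\tag{3–1}$$

Let $V$ be smooth, and let $Z$ be a cycle of codimension $c$ on $V$. By [Kr] and [BW1, Theorem 1.18], the restriction of $\mathrm{cl}(Z)$ mod $2$ to $V(\mathbf R)$ is
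$$\sum_{j=0}^c\mathrm{Sq}^j(\mathrm{cl}_{\mathbf R}(Z))\,\omega^{c-j}.\tag{3–2}$$
In particular, its component in $H^c(V(\mathbf R);\mathbf F_2)$ is $\mathrm{cl}_{\mathbf R}(Z)$. Also, $h$ restricts to $\omega\eta+\eta^2$.

*Proof of Theorem 0.5.* By Theorem 0.1, $\mathrm{cl}(Z)$ extends to an equivariant class on $P(\mathbf C)$. Reduce this class mod $2$, restrict it to $P(\mathbf R)$, and take its component in $H^c(P(\mathbf R);\mathbf F_2)$. By (3–2) and the naturality of (3–1), the result extends $\mathrm{cl}_{\mathbf R}(Z)$.

For $P=\mathbf P^{2c}$, the group $H^c(P(\mathbf R);\mathbf F_2)$ is generated by $\eta^c$, and this class is algebraic. ∎

*Proof of Theorem 0.2.* By the projective bundle formula,
$$H^4_G(\mathbf P^4(\mathbf C);\mathbf Z(2))=H^0(G;\mathbf Z)\,h^2\oplus H^2(G;\mathbf Z(1))\,h\oplus H^4(G;\mathbf Z(2)).$$
The middle group is zero, and the last one is $\mathbf Z/2$ with generator $\omega^4$. So Theorem 0.1 gives $\mathrm{cl}(Z)=mh^2+\varepsilon\omega^4$. Forgetting $G$ and intersecting with $h$, we find $\deg Z=md$.

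If $X(\mathbf R)$ is non-empty, it is Zariski dense in $X$. Choose a real point outside the support of $Z$. At this point $\mathrm{cl}(Z)$ and $h$ restrict to zero, while $\omega^4$ does not. Hence $\varepsilon=0$. Now (3–2) gives $\mathrm{cl}_{\mathbf R}(Z)=m\eta^2$. ∎

From now on, let $X\subset\mathbf P^4$ be any smooth real hypersurface with $X(\mathbf R)=\emptyset$. Its degree $d$ is even. The quotient $M=X(\mathbf C)/G$ is a closed $6$-manifold, and $H^*_G(X(\mathbf C);\mathbf F_2)=H^*(M;\mathbf F_2)$. For a class $a$ of degree $6$, write $\langle a\rangle\in\mathbf F_2$ for its value on $[M]$.

The next lemma is a case of [BW1, Theorem 3.6]. We include the short proof.

**Lemma 3.1.** *If $Z\subset X$ is a geometrically integral curve of geometric genus $g$, then*
$$\langle\omega^2\,\mathrm{cl}(Z)\rangle\equiv1-g\pmod 2.$$

*Proof.* Let $\tilde Z$ be the normalization of $Z$, and put $\Gamma=\tilde Z(\mathbf C)/G$. This is a closed surface of Euler characteristic $1-g$. Its orientation covering is $\tilde Z(\mathbf C)$, so its first Stiefel–Whitney class is the pull-back of $\omega$.

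The class $\mathrm{cl}(Z)$ mod $2$ is Poincaré dual to the image of $[\Gamma]$ in $M$. Hence $\langle\omega^2\,\mathrm{cl}(Z)\rangle$ is the value of $w_1(\Gamma)^2$ on $[\Gamma]$. This value is $\chi(\Gamma)$ mod $2$. ∎

**Lemma 3.2.** *One has $\langle\omega^2h^2\rangle=\langle\omega^6\rangle\equiv d/2\pmod 2$.*

*Proof.* Apply Lemma 3.1 to a smooth plane section. It gives
$$\langle\omega^2h^2\rangle\equiv 1-\frac{(d-1)(d-2)}2=\frac{d(3-d)}2\equiv\frac d2.$$
A general real line meets $X$ in $d/2$ pairs of conjugate points, so also $\langle h^3\rangle\equiv d/2$.

Let $\rho\in H^4_G(\mathbf P^4(\mathbf C);\mathbf F_2)$ be the class dual to the submanifold $\mathbf P^4(\mathbf R)$. The normal bundle of this submanifold is its tangent bundle, with $G$ acting by $-1$. The total Stiefel–Whitney class of $\mathbf P^4(\mathbf R)$ is $(1+\eta)^5=1+\eta+\eta^4$. Thus $\rho$ restricts on $\mathbf P^4(\mathbf R)$ to
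$$\omega^4+\omega^3\eta+\eta^4.$$

The group $H^4_G(\mathbf P^4(\mathbf C);\mathbf F_2)$ has the basis $\omega^4,\ \omega^2h,\ h^2$. These classes restrict to the linearly independent classes
$$\omega^4,\qquad\omega^3\eta+\omega^2\eta^2,\qquad\omega^2\eta^2+\eta^4.$$
So $\rho=\omega^4+\omega^2h+h^2$. Since $X(\mathbf C)$ does not meet $\mathbf P^4(\mathbf R)$, we get
$$\omega^4+\omega^2h+h^2=0\quad\text{on }M.\tag{3–3}$$

Multiplying (3–3) by $h$ gives $\langle\omega^4h\rangle=\langle\omega^2h^2\rangle+\langle h^3\rangle=0$. Multiplying it by $\omega^2$ then gives $\langle\omega^6\rangle=\langle\omega^2h^2\rangle$. ∎

*Proof of Theorem 0.3.* Let $Z\subset X$ be a geometrically integral curve of geometric genus $g$. By (0–3) and Lemmas 3.1 and 3.2,
$$1-g\equiv(m+\varepsilon)\,\frac d2\pmod2.$$
If $4$ divides $d$, it follows that $g$ is odd. If $d\equiv2\pmod4$, a smooth plane section has even genus $(d-1)(d-2)/2$. ∎

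*Remark 3.3.* Our results concern cycle classes. We do not compute the Chow group $CH^2(X)$, and we do not decide whether $\omega^4$ is algebraic when $X(\mathbf R)=\emptyset$. The argument also does not reach codimension greater than $c$, because (1–1) controls only the lowest relative homology group.
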